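\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introA}{Theorem \ref{lower}}
\newtheorem*{introB}{Theorem \ref{covers}}
\newtheorem*{introC}{Theorem \ref{geography}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rank}{\operatorname{rank}}

\title{Cut Number, Betti Number and Volume of a 3--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sikora and Kerler asked whether $c(X)\geq\frac13\beta_1(X)$ for every closed
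3--manifold $X$, where $c(X)$ is the cut number. Harvey, Sikora and
Leininger--Reid gave counterexamples. We show that the inequality is true for
all graph manifolds, and true in general up to an error linear in the simplicial
volume. This error is of the right order: the least simplicial volume of a
3--manifold with $\beta_1=b$ and cut number $c$ is comparable to
$\max(b-3c,0)$. The extreme case already occurs among the covers of a single
closed hyperbolic 3--manifold, in a tower whose Betti numbers grow linearly
with the degree while the cut number stays equal to 1.
\end{abstract}

\section{Introduction}

Manifolds are connected and orientable unless they arise as hypersurfaces, which
may be disconnected. The \emph{cut number} $c(X)$ of a closed manifold $X$ is
the largest number of components of a closed 2--sided hypersurface whose
complement is connected. It is also the largest rank of a free quotient of
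$\pi_1(X)$. It adds under connected sum of 3--manifolds, and
$1\leq c(X)\leq\beta_1(X)$ whenever $\beta_1(X)>0$; see \cite[Section 1]{Har}.

A closed surface has $\beta_1=2c$, and the 3--torus has $\beta_1=3c$. Divisibility
properties of quantum invariants (see \cite{CM,GM}) led Sikora and Kerler to the
following problem.

\begin{question}\label{SK}
Does every closed 3--manifold satisfy $\beta_1(X)\leq 3c(X)$?
\end{question}

Harvey \cite{Har} produced hyperbolic 3--manifolds with cut number 1 and any
prescribed positive Betti number. Other counterexamples are due to Sikora
\cite{Sik} and to Leininger and Reid \cite{LR}. These results leave open the
problem behind Question \ref{SK}: what lower bound does homology give for the cut
number? We answer this in terms of the simplicial volume $\|X\|$. The constant
3 turns out to be correct, and only the hyperbolic pieces of the geometric
decomposition can violate it. We write $x_+=\max(x,0)$.

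\begin{introA}
Let $X$ be a closed 3--manifold with hyperbolic pieces $H_1,\dots,H_p$. Then
\[
\beta_1(X)\;\leq\;3c(X)+\sum_i\bigl(\beta_1(H_i)-3\bigr)_+\;\leq\;3c(X)+340\,\|X\|.
\]
In particular, Question \ref{SK} has a positive answer for graph manifolds.
\end{introA}

One might expect a much smaller error term. Indeed, the usual way to make Betti
numbers grow in proportion to volume is to pull back covers from a free quotient,
and then the cut number grows at the same rate. We show that linear growth can
occur with no non-abelian free quotient at all. In fact both of the obstructions
of \cite{Har} can be kept. Here $F$ is free of rank 2, $G_k$ is the $k$th term of
the lower central series of $G$, and $X_\phi$ is the infinite cyclic cover defined
by a primitive class $\phi\in H^1(X;\Z)$.

\begin{introB}
Let $Q$ be a finitely presented group with property (T), such as
$\mathrm{SL}_3(\Z)$. There are a closed hyperbolic 3--manifold $X$ and an
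epimorphism $\pi_1(X)\to Q$ such that, for every subgroup of $Q$ of finite index
$n$, the corresponding cover $X'$ satisfies
\[
\beta_1(X')\geq 2n\qquad\text{and}\qquad c(X')=1 .
\]
Moreover $\rank_{\Z[t^{\pm1}]}H_1(X'_\phi)=0$ for every primitive $\phi$, and
$\pi_1(X')$ does not map onto $F/F_4$.
\end{introB}

The two theorems determine, up to constants, all the relations among the three
invariants.

\begin{introC}
For integers $1\leq c\leq b$, let $v(b,c)$ be the infimum of $\|X\|$ over the
closed 3--manifolds with $\beta_1(X)=b$ and $c(X)=c$. There is a constant $C$ such
that
\[
\tfrac{1}{340}\,(b-3c)_+\;\leq\;v(b,c)\;\leq\;C\,(b-3c)_+ .
\]
\end{introC}

The examples of \cite{Har} bound a definite 4--manifold with fundamental group
$\Z^m$, and they use $\binom m2$ surgery curves in addition to a trivial link. We
keep the definite 4--manifold, and we keep Harvey's idea of using positivity at
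$t=1$ to control the Alexander module. We replace $\Z^m$ by the finite index
subgroups of one group, which is built from the expander codes of Tanner and
Sipser--Spielman \cite{Tan,SS}. A link between linear growth of homology,
property $(\tau)$ and good codes was found by Lackenaby \cite{Lac}, who extracts
codes from groups; we go in the opposite direction. Surgery with large coefficients
was used by Zung \cite{Zun} to build 3--manifolds with expansion properties.

The cohomology rings of graph manifolds were studied by Doig and Horn \cite{DH}.
More recently, Ionin, Ivanov, Kuzminskiy and Mikhailov \cite[Theorem G]{IIKM}
found 3--manifolds with free nilpotent quotients whose entire homology cobordism
class has cut number 1. That theorem concerns the failure of nilpotent
obstructions, and gives neither a lower bound for $c$ nor a bound on volume.

The manifold in Theorem \ref{covers} is specially constructed. We have not been
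able to settle the following.

\begin{question}
Does every closed hyperbolic 3--manifold have a finite cover with $\beta_1>3c$?
\end{question}

\section{A Lower Bound}

Cohomology in this section has rational coefficients. For $A\subset X$, let $r(A)$
be the rank of the restriction map $H^1(X)\to H^1(A)$. We begin with an inequality
that holds in every dimension.

\begin{proposition}\label{cutting}
Let $X$ be a closed smooth manifold and $k\geq1$. Let $\Sigma\subset X$ be a closed
2--sided hypersurface, each of whose components has $r\leq k-1$. If $X_1,\dots,X_q$
are the components of the complement of an open tubular neighborhood of $\Sigma$,
then
\[
\beta_1(X)\leq k\,c(X)+\sum_i\bigl(r(X_i)-k\bigr)_+ .
\]
\end{proposition}

\begin{proof}
Call the $X_i$ \emph{pieces}. Choose a spanning tree of the dual graph, and let
$\Sigma_1,\dots,\Sigma_\ell$ be the components of $\Sigma$ that correspond to the
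remaining edges. Each subtree determines a compact connected submanifold
$Z\subset X$, consisting of its pieces and the collars that join them. We refer to
$Z$ itself as a subtree. Put
\[
V(Z)=\ker\bigl(H^1(Z)\to H^1(\partial Z)\bigr).
\]
A class in $V(Z)$ comes from $H^1(Z,\partial Z)$, so it extends to $X$.

Let $Y$ be the whole spanning tree. The classes in $H^1(X)$ that vanish on
$\Sigma_1,\dots,\Sigma_\ell$ form a subspace of codimension at most $(k-1)\ell$.
They restrict into $V(Y)$, and the kernel of $H^1(X)\to H^1(Y)$ has dimension
$\ell$. Hence
\begin{equation}\label{loops}
\beta_1(X)\leq k\ell+\dim V(Y).
\end{equation}

We claim that the interior of every subtree $Z$ contains a closed 2--sided
hypersurface with connected complement in $Z$, whose number $s$ of components
satisfies
\begin{equation}\label{tree}
\dim V(Z)\leq ks+\sum_{X_i\subset Z}\bigl(r(X_i)-k\bigr)_+ .
\end{equation}
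We use induction on the number of pieces. If $V(Z)=0$, the empty hypersurface
works. Otherwise choose a root of $Z$. For a piece $P$, let $Z_P$ be the subtree
formed by $P$ and its descendants. We can choose $P$ so that $V(Z_P)\neq0$ but
$V(Z_{P'})=0$ for every child $P'$ of $P$. Let $Z'$ be the subtree, possibly empty,
formed by the pieces outside $Z_P$.

Since classes in $V(Z)$ extend to $X$, the restriction $V(Z)\to H^1(P)$ has rank at
most $r(P)$. A class in its kernel vanishes on $\partial P$ and on $\partial Z$.
So it restricts into $V(Z')$, and into $V(Z_{P'})=0$ for each child $P'$. All the
gluings take place along connected hypersurfaces and follow a tree, so by
Mayer--Vietoris such a class is determined by its restriction to $Z'$. Therefore
\[
\dim V(Z)\leq r(P)+\dim V(Z')\leq k+\bigl(r(P)-k\bigr)_++\dim V(Z').
\]
A nonzero element of $V(Z_P)$ has a multiple dual to a closed oriented hypersurface
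in the interior of $Z_P$. Some component has nonzero intersection number with a loop
in $Z_P$, and so does not separate $Z_P$. Adding this component to the hypersurface
that induction provides in $Z'$ proves the claim.

Apply the claim to $Y$ and adjoin $\Sigma_1,\dots,\Sigma_\ell$. The complement in
$X$ is connected, so $c(X)\geq\ell+s$. Now combine \eqref{loops} and \eqref{tree}.
\end{proof}

Cutting a surface into disks and pairs of pants and taking $k=2$ recovers the
inequality $\beta_1\leq2c$. The analogous decomposition in dimension 3 explains
the constant in Question \ref{SK}.

\begin{theorem}\label{lower}
Let $X$ be a closed 3--manifold with hyperbolic pieces $H_1,\dots,H_p$. Then
\[
\beta_1(X)\;\leq\;3c(X)+\sum_i\bigl(\beta_1(H_i)-3\bigr)_+\;\leq\;3c(X)+340\,\|X\|.
\]
In particular, Question \ref{SK} has a positive answer for graph manifolds.
\end{theorem}

\begin{proof}
By geometrization, $X$ can be cut along spheres and tori into the $H_i$ and Seifert
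manifolds, possibly with some open balls removed. Cut each Seifert manifold further
along vertical tori, so that every base is a pair of pants, an annulus, a M\"obius
band, or a disk with at most one cone point. These Seifert pieces have
$\beta_1\leq3$, and removing balls does not change $\beta_1$. Spheres and tori have
$r\leq2$. Proposition \ref{cutting} with $k=3$ gives the first inequality.

A complete hyperbolic 3--manifold $H$ of finite volume satisfies
$\beta_1(H)\leq334.08\operatorname{vol}(H)$ by \cite{ALM}. Also
$\sum_i\operatorname{vol}(H_i)=v_3\|X\|$, where $v_3<1.015$ is the volume of the
regular ideal tetrahedron \cite{Som,Thu}. This gives the second inequality.
\end{proof}

\begin{remark}
Connected sums of 3--tori give equality. If the hyperbolic pieces all have
$\beta_1\leq k$, where $k\geq3$, the same decomposition gives
$\beta_1(X)\leq k\,c(X)$, no matter how many such pieces there are.
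\end{remark}

\section{The Examples}

Our 3--manifolds are boundaries of 4--manifolds whose finite covers are all
definite. Definiteness lets us pass from the 3--manifold to the fundamental group
of the 4--manifold, and that group is designed so that its cohomology is an
error-correcting code.

\begin{theorem}\label{covers}
Let $Q$ be a finitely presented group with property (T). There are a closed
hyperbolic 3--manifold $X$ and an epimorphism $\pi_1(X)\to Q$ such that, for every
subgroup of $Q$ of finite index $n$, the corresponding cover $X'$ satisfies
\[
\beta_1(X')\geq 2n\qquad\text{and}\qquad c(X')=1 .
\]
Moreover $\rank_{\Z[t^{\pm1}]}H_1(X'_\phi)=0$ for every primitive $\phi$, and
$\pi_1(X')$ does not map onto $F/F_4$.
\end{theorem}

Take $Q=\mathrm{SL}_3(\Z)$ and its principal congruence subgroups of level $2^j$.
We obtain a tower of regular covers in which consecutive degrees have ratio at most
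$256$. So the least volume of a closed hyperbolic 3--manifold with $\beta_1\geq m$
and cut number 1 is comparable to $m$. We record two further consequences before
giving the proof.

\begin{corollary}
Every connected, closed, orientable, non-separating surface $S\subset X'$ has genus
at least $n$.
\end{corollary}

\begin{proof}
Let $Y$ be $X'$ cut along $S$. A nonzero class in $V(Y)$ would give a second surface
that does not separate $Y$, so $V(Y)=0$. As in \eqref{loops},
$2n\leq\beta_1(X')\leq1+2\operatorname{genus}(S)$.
\end{proof}

\begin{corollary}
Let $G=\pi_1(X')$. Let $Y$ be a closed 3--manifold whose group $P$ satisfies
$P/P_4\cong G/G_4$, for example one that is homology cobordant to $X'$. Then $c(Y)=1$
and $\|Y\|\geq(2n-3)/340$.
\end{corollary}

\begin{proof}
The quotient $G/G_4$ determines both $\beta_1$ and the existence of an epimorphism
onto $F/F_4$. It is a homology cobordism invariant by Stallings' theorem \cite{Sta}.
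Apply Theorems \ref{covers} and \ref{lower}.
\end{proof}

We need two lemmas on 4--manifolds. By a \emph{2--handlebody} we mean a compact
connected oriented 4--manifold built from handles of index at most 2. Its boundary
is connected and carries the whole fundamental group. We call it \emph{definite} if
its intersection form on $H_2(\,\cdot\,;\R)$ is positive definite.

Say that a group $G$ has \emph{property $(*)$} if any two homomorphisms
$\phi,\psi\colon G\to\C$ that satisfy
\begin{equation}\label{star}
\phi(g)\psi(h)=\phi(h)\psi(g)\qquad\text{for all commuting }g,h\in G
\end{equation}
are linearly dependent. This property passes to quotients. Free abelian groups have
it, so the next lemma applies in the setting of \cite{Har}.

\begin{lemma}\label{definite}
Let $W$ be a definite 2--handlebody such that $\pi_1(W)$ has property $(*)$, and let
$M=\partial W$. Then $\beta_1(M)=\beta_1(W)$, the module $H_1(M_\phi)$ has rank $0$
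for every primitive $\phi$, and $\pi_1(M)$ does not map onto $F/F_4$. In particular
$c(M)\leq1$.
\end{lemma}

\begin{proof}
The intersection form is nondegenerate, so $H_1(M;\Q)\to H_1(W;\Q)$ is an
isomorphism. Thus any epimorphism $\phi\colon\pi_1(M)\to\Z$ factors through
$G=\pi_1(W)$. Let $R$ be the localization of $\C[t^{\pm1}]$ at the ideal $(t-1)$.
This is a discrete valuation ring, with an involution that inverts $t$ and conjugates
scalars. We use coefficients in $R$ twisted by $t^{\phi}$. It suffices to prove that
\begin{equation}\label{square}
(t-1)^2H_1(M;R)=0 .
\end{equation}
Indeed, $H_1(M;R)$ is the localization of $H_1(M_\phi;\C)$, so \eqref{square} gives
rank $0$. Suppose $\pi_1(M)$ maps onto $F/F_4$, and let $\phi$ be the exponent sum
of one generator of $F$. As in \cite{Har}, $H_1(M_\phi)$ then maps onto
$\Z[t^{\pm1}]/(t-1)^3$, which contradicts \eqref{square}.

First we show that $t-1$ annihilates $H_1(W;R)$. If not, then $H_1(W_\phi;\C)$ maps
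onto $B=\C[t^{\pm1}]/(t-1)^2$. Since
$G/[\ker\phi,\ker\phi]\cong H_1(W_\phi)\rtimes\Z$, we obtain a homomorphism
$G\to B\rtimes\Z$ under which the image of $\ker\phi$ spans $B$ over $\C$. Write it
as
\[
g\longmapsto\bigl(\psi(g)+\theta(g)(t-1),\ \phi(g)\bigr),
\qquad \psi(g),\theta(g)\in\C .
\]
Then $\psi$ is a homomorphism and
$\theta(gh)=\theta(g)+\theta(h)+\phi(g)\psi(h)$. Hence \eqref{star} holds, and $\psi$
is a multiple of $\phi$. So the image of $\ker\phi$ lies in $(t-1)B$, a
contradiction.

Next, the handle chain complex $C_*(W;R)$ is free and stops in degree 2. The module
$H_2(W;R)$ is the kernel of a map to a free module, so it is a direct summand of
$C_2(W;R)$. Setting $t=1$ therefore embeds $H_2(W;R)\otimes_R\C$ in $H_2(W;\C)$, and
takes the $R$--valued intersection form to the restriction of the ordinary hermitian
form. That restriction is definite. So the $R$--valued form has determinant a unit
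of $R$.

By duality and universal coefficients there is an exact sequence
\[
0\to\overline{\Ext^1_R(H_1(W;R),R)}\to H_2(W,M;R)\to
\overline{\Hom_R(H_2(W;R),R)}\to0,
\]
where the bar denotes conjugation of the module structure. We have just seen that
$H_2(W;R)$ maps isomorphically onto the last term. The sequence of the pair $(W,M)$
thus gives
\[
0\to\overline{\Ext^1_R(H_1(W;R),R)}\to H_1(M;R)\to H_1(W;R)\to0 .
\]
Both outer terms are annihilated by $t-1$, which proves \eqref{square}.
\end{proof}

\begin{lemma}\label{handlebody}
Every finitely presented group $\Lambda$ is the fundamental group of a
2--handlebody $W$ such that $\partial W$ is hyperbolic and every finite cover of $W$
is definite.
\end{lemma}

\begin{proof}
Choose a finite presentation with at least one relator, and let $K$ be its
2--complex. Let $W_0$ be the 4--dimensional 1--handlebody on the generators. By
Myers' theorem \cite{Mye}, any link in a closed 3--manifold is homotopic to one with
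hyperbolic complement. So the relators are represented by such a link
$L\subset\partial W_0$. Fix a parallel copy $L^+$ of $L$.

Let $K_0$ be $K$ with a small open disk removed from each 2--cell. There is a map
$f\colon K_0\to W_0$ that takes the 1--skeleton to a spine of $W_0$ and the boundaries
of the removed disks to $L$. Homotope $f$ to a map $f^+$, moving $L$ to $L^+$ across
the annuli between them. In general position the images of $f$ and $f^+$ meet only in
finitely many transverse points in the interiors of 2--cells. Let $b$ be the number
of these points.

Form $W$ by attaching 2--handles along $L$, with framings that differ from the one
given by $L^+$ by $N$ twists. Extend $f$ over $K$ by the cores of the handles. Extend
$f^+$ by disks that lie in the handles and are bounded by $L^+$. With the appropriate
direction of twisting, each such disk meets the core of its handle algebraically $N$
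times. The extended maps are homotopy equivalences $K\to W$. They are homotopic, by a
homotopy that keeps each added disk in its handle. Choose $N>b$ so large that
$\partial W$ is hyperbolic, using Thurston's Dehn surgery theorem \cite{Thu}.

Let $W'$ be a finite cover of $W$, and let $K'$ be the corresponding cover of $K$. A
class in $H_2(W';\R)$ is a cellular cycle $u=\sum u_e\,e$ on $K'$. Intersecting its
images under the lifts of $f$ and $f^+$ gives
\[
u\cdot u=N\sum_e u_e^2+\sum_p\pm\,u_{e(p)}\,u_{e^+(p)} .
\]
Here $p$ runs over the lifts of the $b$ intersection points, and $e(p)$ and $e^+(p)$
are the cells whose images under the two maps meet at $p$. Each cell occurs at most
$b$ times as $e(p)$ and at most $b$ times as $e^+(p)$. So the last sum has absolute
value at most $b\sum u_e^2$, and $u\cdot u\geq(N-b)\sum u_e^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
We construct a finitely presented group $\Lambda$ and a retraction $\Lambda\to Q$.
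The preimage of each subgroup of index $n$ will have property $(*)$ and first Betti
number at least $2n$.

\medskip\noindent\emph{Expansion.}
Fix a finite symmetric generating set of $Q$ that contains $1$. By property (T), the
operator that averages over this set has norm bounded away from $1$ on functions of
sum zero, uniformly over all finite transitive right $Q$--sets. List all words of a
sufficiently large fixed length in these generators, each one four times. This gives
a symmetric list $s_1,\dots,s_d$ that contains $1$, with $4\mid d$, such that
\[
(Tf)(\omega)=\frac1d\sum_i f(\omega s_i)
\]
has norm at most $1/8$ on functions of sum zero, on every such $Q$--set. Let $D$ be
the set of products $s_is_js_k$. It is symmetric and contains $1$ and all the
elements $s_is_j^{-1}$.

Let $Q'\leq Q$ have index $n$, and put $\Omega=Q'\backslash Q$. For
$A,B\subset\Omega$ and $j\geq1$ we have
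\begin{equation}\label{mixing}
\Bigl|\langle 1_A,T^j1_B\rangle-\frac{|A||B|}{n}\Bigr|\leq 8^{-j}\sqrt{|A||B|}.
\end{equation}

\medskip\noindent\emph{The code.}
A \emph{codeword} is a function $y=(y_1,\dots,y_d)\colon\Omega\to\C^d$ such that
\begin{equation}\label{checks}
\sum_{i=1}^d i^h\,y_i(\omega)=0
\qquad\text{and}\qquad
\sum_{i=1}^d i^h\,y_i(\omega s_i^{-1})=0
\end{equation}
for all $\omega\in\Omega$ and all integers $0\leq h<d/4$. There are $dn$ unknowns and
$dn/2$ equations. So the codewords form a space of dimension at least $dn/2\geq2n$.

Let $y$ be a nonzero codeword with support $A\subset\Omega$. The usual estimate for
expander codes shows that $|A|\geq n/64$, as follows. Let $E$ be the set of pairs
$(\omega,i)$ with $y_i(\omega)\neq0$, and let $B=\{\omega s_i:(\omega,i)\in E\}$. By
the Vandermonde determinant, a nonzero vector $(v_i)$ with $\sum_i i^hv_i=0$ for
$0\leq h<d/4$ has more than $d/4$ nonzero entries. The two families of equations in
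\eqref{checks} thus give $|E|\geq d|A|/4$ and $|E|\geq d|B|/4$. By \eqref{mixing},
\[
\frac d4\sqrt{|A||B|}\leq|E|\leq d\,\langle1_A,T1_B\rangle
\leq\frac{d\,|A||B|}{n}+\frac d8\sqrt{|A||B|}.
\]
Hence $\sqrt{|A||B|}\geq n/8$, and $|A|\geq n/64$.

If $A$ and $A'$ are the supports of two nonzero codewords, then \eqref{mixing} with
$j=3$ gives $\langle1_A,T^31_{A'}\rangle>0$. Therefore
\begin{equation}\label{meet}
AD\cap A'\neq\emptyset .
\end{equation}

Join $\omega$ to $\omega g$ by an edge for every $g\in D$. The support $A$ of a
nonzero codeword $y$ is connected in this graph. To see this, note that the points
occurring in any one equation of \eqref{checks} are pairwise equal or adjacent. So
the restriction of $y$ to a component of $A$, extended by zero, is again a codeword.
By \eqref{meet} there cannot be two components.

\medskip\noindent\emph{The group.}
In the free product of $Q$ with the free group on $a_1,\dots,a_d$, write
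$a_i(q)=qa_iq^{-1}$ for $q\in Q$. Let $\Lambda$ be the quotient by the relations
\[
[a_i,a_j(g)]=1,\qquad
\prod_{i=1}^d a_i^{\,i^h}=1,\qquad
\prod_{i=1}^d a_i(s_i^{-1})^{\,i^h}=1,
\]
where $1\leq i,j\leq d$, $g\in D$ and $0\leq h<d/4$. This group is finitely
presented, and it does not depend on $Q'$. We have $\Lambda=J\rtimes Q$, where $J$
is presented by the generators $a_i(q)$ and all the $Q$--conjugates of these
relations.

Put $\Lambda'=J\rtimes Q'$. Since $Q'$ has property (T), its abelianization is
finite. So a homomorphism $\phi\colon\Lambda'\to\C$ is the same thing as a
$Q'$--invariant homomorphism $J\to\C$. The formula $y_i(Q'q)=\phi(a_i(q))$ therefore
identifies $\Hom(\Lambda',\C)$ with the space of codewords. In particular
$\beta_1(\Lambda')\geq2n$.

We now verify property $(*)$. Let $\phi\neq0$ and $\psi$ satisfy \eqref{star}, let
$y$ and $z$ be their codewords, and let $A$ be the support of $y$. The elements
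$a_i(q)$ and $a_j(qg)$ commute for $g\in D$, so
\[
y_i(\omega)\,z_j(\omega g)=y_j(\omega g)\,z_i(\omega)
\qquad(\omega\in\Omega,\ g\in D).
\]
For $\omega\in A$, choose $i$ with $y_i(\omega)\neq0$ and put
$u(\omega)=z_i(\omega)/y_i(\omega)$. Then $z(\omega g)=u(\omega)\,y(\omega g)$ for
every $g\in D$. It follows that $u$ agrees at adjacent points of $A$, and so is a
constant. The codeword $z-uy$ vanishes on $AD$, and by \eqref{meet} it is zero. Thus
$\psi=u\phi$.

\medskip\noindent\emph{The manifold.}
Let $W$ be given by Lemma \ref{handlebody} for $\Lambda$. Put $X=\partial W$, with
the epimorphism $\pi_1(X)\to\Lambda\to Q$. The cover $X'$ bounds the cover $W'$ of
$W$ with fundamental group $\Lambda'$. This is a definite 2--handlebody, so Lemma
\ref{definite} gives all the assertions.
\end{proof}

Finally, we adjust the Betti number so that it takes any prescribed value.

\begin{theorem}\label{geography}
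For integers $1\leq c\leq b$, let $v(b,c)$ be the infimum of $\|X\|$ over the
closed 3--manifolds with $\beta_1(X)=b$ and $c(X)=c$. There is a constant $C$ such
that
\[
\tfrac{1}{340}\,(b-3c)_+\;\leq\;v(b,c)\;\leq\;C\,(b-3c)_+ .
\]
\end{theorem}

\begin{proof}
The lower bound is Theorem \ref{lower}. For the upper bound, we first find for each
$m\geq1$ a closed 3--manifold $M_m$ with $\beta_1=m$, cut number 1 and
$\|M_m\|\leq C_0m$, where $C_0$ does not depend on $m$.

Use the construction above with $Q=\mathrm{SL}_3(\Z)$. Fix a link $\alpha\subset X$
whose components represent $a_1,\dots,a_d$ in $\Lambda$, and let $E$ be its exterior.
Choose $Q'$ of index $n$ with $m\leq n\leq256m$. The preimage of $\alpha$ in $X'$ has
$dn$ components. They represent the elements $a_i(q)$, so they span $H_1(W';\Q)$.
Select $\beta_1(W')-m$ of them that are linearly independent, and attach 2--handles
to $W'$ along these, with any framings. Call the result $W''$.

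By linear independence, $\beta_1(W'')=m$ and $H_2(W';\R)\to H_2(W'';\R)$ is an
isomorphism. So $W''$ is definite. Its fundamental group is a quotient of $\Lambda'$,
and so has property $(*)$. By Lemma \ref{definite}, $M_m=\partial W''$ has
$\beta_1=m$ and cut number 1. It is a Dehn filling of an $n$--fold cover of $E$.
Simplicial volume is multiplicative in finite covers and does not increase under Dehn
filling \cite{Thu}. Hence
\[
\|M_m\|\leq n\,\|E,\partial E\|\leq256\,\|E,\partial E\|\,m .
\]

All three invariants add under connected sum. The manifolds $S^1\times S^2$, the
Heisenberg nilmanifold and $T^3$ have cut number 1, simplicial volume $0$, and Betti
numbers $1$, $2$ and $3$ respectively. If $b\leq3c$, a suitable connected sum of $c$
of these shows that $v(b,c)=0$. If $b>3c$, put $m=b-3c+3$, so that $m\leq4(b-3c)$.
The connected sum of $M_m$ with $c-1$ copies of $T^3$ has Betti number $b$, cut number
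$c$, and simplicial volume at most $4C_0(b-3c)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} I.~Agol, C.~Leininger and D.~Margalit, \emph{Pseudo-Anosov stretch
factors and homology of mapping tori}, J. London Math. Soc. 93 (2016), 664--682.

\bibitem{CM} T.~Cochran and P.~Melvin, \emph{Quantum cyclotomic orders of
3--manifolds}, Topology 40 (2001), 95--125.

\bibitem{DH} M.~Doig and P.~Horn, \emph{On the intersection ring of graph
manifolds}, arXiv:1412.3990.

\bibitem{GM} P.~Gilmer and G.~Masbaum, \emph{Integral lattices in TQFT},
arXiv:math/0411029.

\bibitem{Har} S.~Harvey, \emph{On the cut number of a 3--manifold}, Geom. Topol. 6
(2002), 409--424.

\bibitem{IIKM} V.~Ionin, S.~O.~Ivanov, A.~Kuzminskiy and R.~Mikhailov,
\emph{Pronilpotent completions of groups and concordance theory}, arXiv:2612.34007.

\bibitem{Lac} M.~Lackenby, \emph{Large groups, property $(\tau)$ and the homology
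growth of subgroups}, Math. Proc. Cambridge Philos. Soc. 146 (2009), 625--648.

\bibitem{LR} C.~Leininger and A.~Reid, \emph{The co-rank conjecture for 3--manifold
groups}, Algebr. Geom. Topol. 2 (2002), 37--50.

\bibitem{Mye} R.~Myers, \emph{Excellent 1--manifolds in compact 3--manifolds},
Topology Appl. 49 (1993), 115--127.

\bibitem{Sik} A.~Sikora, \emph{Cut numbers of 3--manifolds}, Trans. Amer. Math. Soc.
357 (2005), 2007--2020.

\bibitem{SS} M.~Sipser and D.~Spielman, \emph{Expander codes}, IEEE Trans. Inform.
Theory 42 (1996), 1710--1722.

\bibitem{Som} T.~Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981),
445--454.

\bibitem{Sta} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra
2 (1965), 170--181.

\bibitem{Tan} R.~M.~Tanner, \emph{A recursive approach to low complexity codes}, IEEE
Trans. Inform. Theory 27 (1981), 533--547.

\bibitem{Thu} W.~Thurston, \emph{The geometry and topology of three-manifolds},
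Princeton lecture notes, Chapters 5 and 6.

\bibitem{Zun} J.~Zung, \emph{Expansion and torsion homology of 3--manifolds},
preprint, 2024.

\end{thebibliography}

\end{document}
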